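\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\mathrm{nc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\IA}{{\mathbb A}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IG}{{\mathbb G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\oO}{\overline{\cO}}
\newcommand{\hx}{\widehat{x}}
\newcommand{\tg}{\tilde g}

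\begin{document}

\title[Resolution except for singularities of index two]
{Resolution except for semi-log-canonical singularities of index two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bierstone, Lairez and Milman showed that a variety of dimension at most three
can be desingularized, without modifying its normal crossings points, up to a
finite list of singularities. These singularities are semi-log-canonical and
Gorenstein. We prove that, for quasi-projective varieties of any given
dimension, there is an explicit finite list of Cohen--Macaulay
semi-log-canonical singularities of index at most two which serves the same
purpose. The bound two is optimal in every dimension $\geq 4$. The obstruction
to index one is a monodromy permutation of the branches that is odd and of
order greater than two; when there is none, we obtain a Gorenstein model.
\end{abstract}

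\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The branches of a normal crossings variety can be permuted by a small loop
around a worse singular point. This monodromy is what prevents resolution of
singularities except for normal crossings. The theme of this article is that,
however complicated the monodromy may be, only its sign need be seen by the
canonical class.

A \emph{variety} is a reduced quasi-projective scheme of pure dimension over an
algebraically closed field $\Bbbk$ of characteristic zero. The \emph{normal
crossings locus} $X^{\nc}$ consists of the points where $X$ is \'etale-locally
a hypersurface $x_1\cdots x_k=0$, $k\geq 1$.

\begin{example}\label{ex:cp}
Let $\zeta$ be a primitive $k$th root of unity. The \emph{cyclic point} cp$k$
is the origin of the hypersurface
$$
\prod_{j=0}^{k-1}\Bigl(\sum_{i=0}^{k-1}\zeta^{ij}w^{i/k}x_i\Bigr)=0
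$$
in $\IA^{k+1}$. It has $k$ transverse branches along the punctured $w$-axis,
and a loop around $0$ permutes them cyclically. As Koll\'ar observed for the
pinch point cp2 \cite{K1}, a birational morphism that preserves the punctured
axis also preserves this permutation.
\end{example}

Koll\'ar asked which singularities have to be admitted if $X^{\nc}$ is to be
preserved. The main theorem of Bierstone and Milman \cite{BM}, completed with
Lairez in \cite{BLM}, gives a finite list when $\dim X\leq3$. Its members are
hypersurface singularities, and one checks on their normalizations that they
are semi-log-canonical.

Recall that $X$ is \emph{semi-log-canonical} (\emph{slc}) if it is $S_2$, has
only nodes in codimension one, $K_X$ is $\IQ$-Cartier, and the normalization
together with the conductor is a log canonical pair \cite[Ch.\,5]{K2}. The
\emph{index} is the least $m>0$ such that $mK_X$ is Cartier.

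\begin{question}\label{qu}
Is there, in every dimension, a finite list of Gorenstein slc singularities
that suffices for desingularization preserving $X^{\nc}$? If not, how small can
the index be made?
\end{question}

\begin{theorem}\label{thm:main}
For each $d$, there is an explicit finite class $\cS_d$ of Cohen--Macaulay slc
singularities of index at most two (Definition \ref{def:list}) with the
following property. For every variety $X$ of dimension $d$, there is a
projective birational morphism $\sigma: X'\to X$ such that
\begin{enumerate}
\item $\sigma$ is an isomorphism over $X^{\nc}$;
\item every germ of $X'$ is \'etale-locally isomorphic to a member of $\cS_d$.
\end{enumerate}
In particular, $X'$ is slc and $2K_{X'}$ is Cartier.
\end{theorem}

To describe when the factor two is needed, let $U_k\subset X^{\nc}$ be the
locus of points with exactly $k$ branches. The branches form an \'etale
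covering of $U_k$ of degree $k$. An arc $\operatorname{Spec}\Bbbk[[u]]\to X$
with generic point in $U_k$ therefore determines a permutation, up to
conjugacy. We call these the \emph{monodromy permutations} of $X$.

\begin{theorem}\label{thm:gor}
\begin{enumerate}
\item If every monodromy permutation of $X$ is even or of order two, then $X'$
in Theorem \ref{thm:main} can be chosen Gorenstein.
\item Suppose that, for some $k$, the monodromy around some prime divisor of
the normalized closure of $U_k$ is odd and of order $>2$. Then there is no
proper birational morphism $X'\to X$, isomorphic over $X^{\nc}$, with $X'$ slc
and $K_{X'}$ Cartier.
\item If the hypothesis of {\rm(1)} fails, then there is a sequence of
blowings-up $X_1\to X$ over $X\setminus X^{\nc}$ such that no $X'$ as in
{\rm(2)} dominates $X_1$.
\end{enumerate}
\end{theorem}

The hypothesis of (1) holds in any dimension if $X^{\nc}$ has at most three
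branches at each point. It also holds if $d\leq3$, since $U_4$ is then finite.
On the other hand, (2) applies to $\mathrm{cp}4\times\IA^{d-4}$. This answers
Question \ref{qu}:

\begin{corollary}
The optimal bound on the index of slc desingularizations preserving normal
crossings is $1$ if $d\leq3$, and $2$ for every $d\geq4$.
\end{corollary}

\subsection{The list of singularities}\label{subsec:list}
Set $N:=2(d+1)!$. Let $k\geq1$ and $I\subset\{1,\dots,k\}$, and write the
coordinates of $\IA^{d+1}$ as
\begin{equation}\label{eq:coords}
x_1,\dots,x_k,\qquad c_a\ (a\in I),\qquad v_1,\dots,v_r,\qquad y_1,y_2,\dots .
\end{equation}
Put $c_a:=1$ for $a\notin I$, $\hx_a:=\prod_{b\neq a}x_b$ and $t_a:=c_a/x_a$.
Let $V:=(x_1\cdots x_k=0)$. Its dualizing sheaf is generated by the residue
$\theta$ of $dx\wedge dc\wedge dv\wedge dy/(x_1\cdots x_k)$. Define
\begin{equation}\label{eq:pzh}
p:=\sum_a c_a\hx_a,\qquad z|_{(x_a=0)}:=\sum_{b\neq a}t_b,\qquad
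h:=p^Nz^{N-1},
\end{equation}
except that, if $k=1$, we take $z=1$ or $z=y_1$. The function $h=p\,(pz)^{N-1}$
is regular on $V$, because $pz$ is regular on each branch and $p$ lies in the
conductor.

\begin{definition}\label{def:list}
Let $v:=v_1\cdots v_r$, and let $W\subset V\times\IP^1$ be given by $vs=h$,
where $s$ is the coordinate of $\IP^1$. Let $G$ be an abelian group of monomial
matrices, with $N$th roots of unity as nonzero entries, which preserves $V$ and
is diagonal on the $v_l$. Assume that
\begin{enumerate}
\item no $g\neq1$ fixes a divisor of $V$ pointwise;
\item $(\theta/v)^{\otimes2}$ is $G$-invariant;
\item if $r>0$, then $\theta/h$ is $G$-invariant.
\end{enumerate}
The class $\cS_d$ consists of the germs of all such quotients $W/G$ at the
points over $0\in V$.
\end{definition}

There are finitely many choices of the data. If $r=0$, then $W=V$. If $r>0$,
rescaling $v_1$ identifies the points with $s\neq0,\infty$. So $\cS_d$ is
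finite. The following example explains the equation $vs=h$, with a simpler
function in place of \eqref{eq:pzh}.

\begin{example}\label{ex:tail}
Let $V=(x_1\cdots x_k=0)\times\IA^1_v$, $k\geq 3$, and let a cyclic group of
order $k$ act by $v\mapsto\zeta v$, $x_a\mapsto\lambda x_{a+1}$, where
$\lambda=(-1)^{k-1}\zeta$. Then $\theta$ is multiplied by $\lambda$, so the
quotient has index at least $k/2$. Now take $h=x_1+\dots+x_k$. On $W=(vs=h)$,
the dualizing sheaf is generated by $\theta/v$ for $s\neq\infty$, and by
$\theta/h$ for $s\neq0$. The first form is multiplied by $(-1)^{k-1}$ and the
second is invariant. So the index drops to at most two.

When $k=3$, write the equation of $V$ in eigencoordinates as
$a^3+b^3+h^3-3abh=0$, with $a$ invariant. The invariants $a$, $s$, $w=v^3$,
$u=vb$ then satisfy $u^3+wa^3+w^2s^3-3wsau=0$. This is the singularity cp3 of
\cite{BM}.
\end{example}

\subsection{Comparison with earlier results}\label{subsec:earlier}
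Belotto da Silva, Bierstone and Ronzon Lavie \cite{BBR} extended the theorem of
\cite{BM} to dimension four. Their list contains cp4, which is not slc. In
arbitrary dimension, normal crossings can be preserved using weighted
blowings-up and orbifolds, by work of Belotto da Silva and Bierstone \cite{BB},
W{\l}odarczyk \cite{W}, and Abramovich and Temkin \cite{AT}; see also
\cite{BBB}. The coarse spaces in \cite{BB,AT} have singularities from finite
lists of abelian quotients of normal crossings. These lists include cyclic
quotients like that at the beginning of Example \ref{ex:tail}, so their indices
are unbounded as $d$ grows. Theorem \ref{thm:main} keeps finiteness and the slc
property, and reduces the index to its optimal value.

A blowing-up of a hypersurface with smooth centre is again a hypersurface. By
Theorem \ref{thm:gor}(2), therefore, neither the hypersurface condition nor the
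smooth centres of \cite{BM} can be retained together with the slc property when
$d\geq4$. We do not claim that $\cS_d$ is a smallest class. Our morphism
$\sigma$ depends on a general section of a line bundle, and is not claimed to
be functorial.

The proof starts from W{\l}odarczyk's theorem (Theorem \ref{thm:W}) and uses
descending induction over strata, as in \cite{BM}. In Section \ref{sec:mark},
we globalize the function $h$. In Section \ref{sec:clean}, we arrange that the
stabilizers satisfy Definition \ref{def:list}. This uses the toric resolution
step which also underlies Bergh's destackification \cite{Be}. One further
blowing-up finishes the construction (Section \ref{sec:slc}). The obstruction
(Section \ref{sec:mon}) rests on the sign of the iterated Poincar\'e residue,
familiar from Koll\'ar's theory of log canonical centres \cite[Ch.\,4]{K2}. The
Appendix collects what we use about orbifolds.

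\section{Markings and traces}\label{sec:mark}

Set $U:=X^{\nc}$. A \emph{model} is a normal crossings pair $(\cX,E)$ (see
\S\ref{subsec:orb}) over $X$, with coarse space projective over $X$, such that
$\cX\setminus E$ is the inverse image of $U$ and is isomorphic to $U$. A model
exists: embed $X$ as a closed subvariety of a smooth variety and apply Theorem
\ref{thm:W}, taking $E$ to be the exceptional divisor.

\subsection{Markings}
Let $\mathfrak c$ be the conductor ideal of $X$. Choose a line bundle $A$ and a
finite-dimensional space of sections that generates $\mathfrak c\otimes A$. Let
$p_0$ be a general member. Locally on $U$, we have $p_0=\sum c_a\hx_a$, where
$c_a$ is uniquely determined on the branch $(x_a=0)$. At a point of $U_k$, the
sections give all possible values of $(c_1,\dots,c_k)$. By Bertini's theorem,
those $c_a$ which vanish at any given point of $U_k$ have independent
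differentials on $U_k$.

\begin{definition}
A point $q$ of a model is \emph{marked} if there are coordinates
\eqref{eq:coords} at $q$, with $E=(v_1\cdots v_r=0)$, in which
$$
p_0=\text{unit}\cdot v^\alpha p,\qquad \alpha\in\IZ^r,
$$
where $p$ is as in \eqref{eq:pzh}. We call these \emph{marked coordinates}, and
call $(k,|I|)$ the \emph{type} of $q$.
\end{definition}

It suffices that $p_0=v^\alpha\sum c_a\hx_a$ with regular $c_a$, where those
$c_a$ which vanish at $q$, together with the $v_l$, have independent
differentials on $(x=0)$. Indeed, if $c_a$ is a unit, we replace $x_a$ by
$x_a/c_a$. So the marked points form an open set containing $U$.

\begin{lemma}\label{lem:mark}
There is a model in which every point is marked.
\end{lemma}

\begin{proof}
Assume that all points with more than $k$ branches are marked. Let $S$ be the
stratum of points with $k$ branches. The set $T$ of unmarked points of $S$ is
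closed in $\cX$ and contained in $E$. Let $C$ be the closure in $S$ of the
divisor $(\prod c_a=0)$ of $S\setminus E$. Then $C+E|_S$ is normal crossings
outside $T$. Apply Theorem \ref{thm:W} to $C\subset S$ and $E|_S$, and lift the
blowings-up to $\cX$ as in \S\ref{subsec:wt}. The centres are proper over $T$,
hence closed. We can thus assume that $C+E|_S$ is normal crossings. We now
write $T$ for its inverse image in $S$.

Take a small affine chart $V$ at $q\in S$. Let $w_1,w_2,\dots$ be those $v_l$
whose divisors on $S$ lie in $T$, and let $w$ be their product. On
$V\setminus E$, write $p_0=\sum c_a\hx_a$. The divisor on $S$ of any other
$v_l$ contains marked points, so the order of $c_a|_{(x_a=0)}$ along $(v_l=0)$
is independent of $a$. After dividing $p_0$ by a monomial, we can therefore
take $c_a\in\cO(V)[1/w]$, with $c_a|_S$ not divisible by any of these other
$v_l$.

Each $c_a|_S$ is now a unit times a Laurent monomial $w^{\mu_a}$ times a
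monomial in the equations of the branches of $C$. Every stratum of $C$ meets
$S\setminus E$, where the vanishing $c_a$ have independent differentials. So
the latter monomials are either $1$ or distinct coordinates. Thus
$$
c_a=w^{\mu_a}(c_a^0+\iota_a),\qquad \iota_a\in(x_1,\dots,x_k)\,\cO(V)[1/w],
$$
where each $c^0_a$ is a unit or a coordinate, and these coordinates and the
$v_l$ are independent on $S$. If $k=1$, then $\iota_a=0$ and we are done.

Otherwise, we blow up in turn each component $(x=w_j=0)$ of $E|_S$ that lies in
$T$, with weight $1$ on $w_j$ and weight $M+\mu_{aj}$ on $x_a$ (compare the
splitting theorem of \cite{BB}). The integers $\mu_{aj}$ are orders of
vanishing, so these weighted centres are globally defined. Near the strict
transform of $S$, the effect is to substitute
$x_a=x_a'\prod_jw_j^{M+\mu_{aj}}$. Hence
$$
p_0=\text{monomial}\cdot\sum_a(c_a^0+\iota_a)\,\hx{}'_a .
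$$
Finitely many charts cover $T$. For large $M$, every $\iota_a$ is therefore
regular and vanishes on $S$. All points with at least $k$ branches are now
marked, and we conclude by descending induction.
\end{proof}

From now on, all points are marked. The local functions $p$ define a Cartier
divisor on $\cX$. The type is upper semicontinuous for the lexicographic order,
and the points of type $(k,i)$ form a smooth stratum $S_{k,i}$, given locally
by $(x=0,\ c_a=0,\ a\in I)$. Let $\oO$ denote the normalization of $\cO$. An
element $g\neq1$ of a stabilizer is a \emph{reflection} if it fixes a divisor
of the chart pointwise.

\begin{lemma}\label{lem:coords}
\begin{enumerate}
\item There are marked coordinates at $q$ in which $G_q$ is diagonal on $v,y$
and permutes the $x_a$ and the $c_a$ up to scalars. The scalars can be taken to
be values of characters of $G_q$. If $k\geq2$, there is a character $\tau$ such
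that $g\,t_a=\tau(g)\,t_{g(a)}$ for all $a$.
\item A reflection multiplies one $v_l$ by a scalar and fixes the other
coordinates.
\item Let $k\geq2$, and let $z_0$ be the function equal to $\sum_{b\neq a}t_b$
on $(x_a=0)$. A change of marked coordinates multiplies $z_0$ by a unit of
$\cO$, modulo $\oO$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose semi-invariant equations $p$ and $v_l$, and generators $x_a$ of the
ideals of the branches that are permuted up to scalars. The coefficients
$c_a|_{(x_a=0)}$ of $p$ are then permuted up to scalars. Lift them
equivariantly, replace $x_a$ by $x_a/c_a$ whenever $c_a$ is a unit, and
complete the coordinate system by eigenfunctions $y_j$. The terms $c_a\hx_a$ of
$p$ are permuted up to a common scalar, and hence so are the $t_a$. Finally,
for $a\in I$, the character by which the stabilizer of $a$ acts on $c_a$
extends to a character $\chi$ of the abelian group $G_q$. By rescaling each
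pair $(x_b,c_b)$ in the orbit of $a$ by a common constant, we get
$gc_b=\chi(g)c_{g(b)}$.

(2) The fixed divisor lies in $E$, so it is of the form $(x_a=v_l=0)$. Thus $g$
fixes all coordinates except perhaps $x_a$ and $v_l$. If $k\geq2$, then $g$
fixes $t_b$ for $b\neq a$. So $\tau(g)=1$, and $g$ fixes $x_a$.

(3) Suppose that $x_b'=u_bx_b$ and $p'=\varepsilon p$, with units $u_b$ and
$\varepsilon$. Put $u=\prod u_b$. Then $c_b'\equiv\varepsilon u_bc_b/u$ modulo
$x_b$, so $t_b'-(\varepsilon/u)t_b$ is regular.
\end{proof}

\subsection{Traces}
The function $z$ of \eqref{eq:pzh} need not exist globally. We need it only
along part of $E$.

\begin{definition}
Let $P$ be a sum of some of the divisors $E_l$, with local equation $v_P$. A
\emph{trace} along $P$ is an $\cO$-module $\Lambda$ of rational functions on
$\cX$ which, at every point $q$, has the form $\Lambda=\cO z+v_P\oO$, where
\begin{enumerate}
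\item if $k\geq2$, then $z-z_0\in\oO$;
\item if $k=1$, then $z$ is regular; if moreover $q\in P$, then $z$ is a unit
or can be taken as one of the marked coordinates $y_j$.
\end{enumerate}
\end{definition}

By Lemma \ref{lem:coords}(3), the modules $\cO z_0+\oO$ define a trace along
$P=0$.

At a point of $P$, any other choice of $z$ has the form
$\varepsilon z+v_P\rho$, with $\varepsilon$ a unit and $\rho\in\oO$. Since
$pz\in\oO$ and $p\,\oO\subset\cO$, the function $h=p\,(pz)^{N-1}$ is well
defined modulo $v_P\cO$, up to a unit. It vanishes on no component of $P$. So
$h$ defines a Cartier divisor $H$ on $P$.

If $k\geq2$, a comparison of poles shows that $gz\equiv\varepsilon z$ with
$\varepsilon(q)=\tau(g)$. Hence, for $q\in P$ and $g^N=1$,
\begin{equation}\label{eq:charH}
g\text{ acts on the fibre of }\cO_P(-H)\text{ by }\tau(g)^{-1}.
\end{equation}

\begin{lemma}\label{lem:blup}
Consider a weighted centre supported in $E\cap S_{k,i}$, $k\geq2$, which is
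given in marked coordinates by weights such that
\begin{equation}\label{eq:homog}
\operatorname{wt}x_a=\operatorname{wt}c_a+M,\qquad a=1,\dots,k,
\end{equation}
where $M>0$ and $\operatorname{wt}c_a=0$ for $a\notin I$. Let $F=(f=0)$ be the
exceptional divisor, and let $P'$ be the sum of $F$ and the strict transform of
$P$. Then every point of the blowing-up is marked, and
$f^M\Lambda\,\cO+v_{P'}\oO$ is a trace along $P'$. Points of $F$ have type
$\leq(k,i)$, with equality exactly on the strict transform of $S_{k,i}$.
\end{lemma}

\begin{proof}
We use the coordinates of \S\ref{subsec:wt}. By \eqref{eq:homog}, $p$ is a
power of $f$ times $\sum c_a'\hx{}'_a$. This gives the assertions about
markings and types. On the branch $(x_a'=0)$, we have
$$
z':=f^Mz=\sum_{b\neq a}t'_b+f^M\cdot(\text{regular}).
$$
At a point of $F$, the terms with $x_b'\neq0$ are regular. So $z'$ has the
required form where at least two branches meet.

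Suppose that only the branch $a$ passes through the point, and choose
$b\neq a$. The derivative of $z'$ with respect to $c_b'$ (if $b\in I$) or
$x_b'$ (if $b\notin I$) is nonzero there. Thus $z'$ is a unit, or a coordinate
independent of $f$, $c_a'$ and the $v_l'$.
\end{proof}

\subsection{Removing reflections}\label{subsec:refl}
By Lemma \ref{lem:coords}(2), the reflections along $E_l$ generate a cyclic
group whose order $e_l$ is constant on $E_l$. The group $R\subset G_q$
generated by all reflections is the kernel of the action of $G_q$ on the fibres
of the bundles $\cO(e_lE_l)$. The charts $V/R$, with groups $G_q/R$, therefore
define an orbifold, namely the relative coarse space of the morphism that
classifies these bundles \cite[Thm.\,3.1]{AOV}. Locally, we simply replace
$v_l$ by $v_l^{e_l}$.

The new orbifold has the same coarse space and no reflections, and its points
are marked. Since $z$ can be chosen $R$-invariant, the invariants of a trace
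form a trace. \emph{We remove reflections now, and after each blowing-up of
Section \ref{sec:clean}.}

\section{Cleaning the stabilizers}\label{sec:clean}

Set $m=1$ if the hypothesis of Theorem \ref{thm:gor}(1) holds, and $m=2$
otherwise. We consider a model with a trace along $P$, together with a sum
$\Delta\leq P$ of some of the $E_l$. Initially, $\Delta=P=0$. Let $\omega$ be
the dualizing sheaf of $\cX$.

\begin{definition}\label{def:clean}
An element $g\in G_q$ is \emph{clean} if $g=1$, or if
\begin{enumerate}
\item $g$ acts nontrivially on the fibre of $\cO(E_l)$, for some $E_l\leq P$;
\item $g^N=1$;
\item $g$ acts trivially on the fibres of $\omega(\Delta)^{\otimes m}$ and of
$\omega|_P(H)$.
\end{enumerate}
The point $q$ is \emph{clean} if all elements of $G_q$ are clean and, in the
case that $q\in\Sing\cX$, every $E_l$ through $q$ belongs to $P$.
\end{definition}

Conditions (1) and (2) are constant along the sector of $g$
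(\S\ref{subsec:orb}). If (1) holds, then this sector lies in $P$, and (3) is
constant along it too. Hence \emph{the unclean points form a closed set}. If
every $E_l$ through $q$ belongs to $P$, then (1) is automatic for $g\neq 1$,
and the clean elements form a subgroup of $G_q$.

\begin{lemma}\label{lem:clean}
There is a model without reflections, with data $P$, $\Lambda$, $\Delta$ as
above, in which every point is clean.
\end{lemma}

We first treat divisors in a stratum. This is the only step of the construction
where the sign of a permutation intervenes.

\begin{lemma}\label{lem:twist}
Let $S=S_{k,i}$, $k\geq2$. Let $B$ be a connected component of $E_l\cap S$
which is closed in $\cX$. Then there is a blowing-up along $B$ as in Lemma
\ref{lem:blup}, and a choice of whether to add $F$ to $\Delta$, such that the
coarse space of $S$ is unchanged and the general point of $B$ becomes clean.
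\end{lemma}

\begin{proof}
The generic stabilizer of $B$ is cyclic, of order $e$ say, and acts faithfully
on $v_l$. Fix a primitive $2e$th root of unity $\zeta$, and let $g$ be the
generator such that $gv_l=\zeta^2v_l$. Let $\pi$ be the permutation of the
branches induced by $g$. It is a monodromy permutation of $X$: take the image
of the $v_l$-axis at a general point of $B$.

We give $v_l$ the weight $2$, $c_a$ a weight $\gamma_a$, and $x_a$ the weight
$\gamma_a+M$, where $\gamma_a$ and $M$ are to be chosen. Near the strict
transform of $S$,
$$
v_l=f^2,\qquad c_a'=c_a/f^{\gamma_a},\qquad t_a'=f^Mt_a .
$$
The new generic stabilizer is generated by the lifting $\tg$ of $g$ such that
$\tg f=\zeta f$.

Let $O\subset I$ be a cycle of $\pi$, of length $\ell$. Then $g^\ell$
multiplies every $c_a$, $a\in O$, by the same $(e/\ell)$th root of unity, while
$\zeta^\ell$ has order $2e/\ell$. So there is a least $\gamma_a>0$ for which
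$$
\tg^{\,\ell}c_a'=
\begin{cases}
c_a' & \text{if }\pi^2=1,\\
(-1)^{\ell-1}c_a' & \text{if }\pi^2\neq1.
\end{cases}
$$
Let $\eta$ be the product of $\sgn\pi$ and the determinant of $\tg$ on the
variables $c'_a$. Then $\eta=\pm1$, and $\eta=\sgn\pi$ if $\pi^2\neq1$.

Put $n:=\ord\pi$ if $\pi^2=1$, and $n:=2\ord\pi$ otherwise. Then $n$ divides
both $2e$ and $N$, $\eta^n=1$, and $\tg^{\,n}$ fixes every $c_a'$. Put
$\xi:=\zeta^{2e/n}$, and choose $M>0$ such that
\begin{equation}\label{eq:M}
\tau(\tg)=\tau(g)\,\zeta^M=(\eta\xi)^{-1}.
\end{equation}
These weights are determined by eigenvalues that are locally constant along
$B$. A change of marked coordinates multiplies $v_l$ and $x_a$ by units, and
replaces $c_a$ by a unit times $c_a$ plus a multiple of $x_a$. So the weighted
centre is globally defined. The blowing-up induces a root construction on $S$,
which does not change the coarse space.

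By \eqref{eq:M}, $\tg^{\,n}$ fixes the $t_a'$, and hence all coordinates except
$f$. Conversely, if $\tg^{\,j}$ has this property, then $\eta^j=1$ and
$(\eta\xi)^j=1$, so that $n\mid j$. Removing reflections therefore replaces $f$
by $w=f^{2e/n}$. Afterwards, $\tg$ has order $n$, and
$$
\tg w=\xi w,\qquad \tg\theta=\eta\xi\,\theta .
$$
By \eqref{eq:charH} and \eqref{eq:M}, $\tg$ acts trivially on $\omega|_P(H)$.

If $\pi^2=1$ and $\eta=-1$, then $\xi=-1$, so $\theta$ is invariant. In this
case, we do not add $F$ to $\Delta$. In all other cases, we add it, and $\tg$
acts on $\omega(\Delta)$ by $\eta$. Then $\eta=1$ unless $\pi$ is odd and
$\pi^2\neq1$, in which case $m=2$. So $\tg$ is clean.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:clean}]
We clean the strata $S=S_{k,i}$ with $k\geq2$ in decreasing order of type.
Assume that all points of higher type are clean. Then the unclean points of $S$
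form a closed subset of $\cX$. All centres below lie over this subset, so that,
by Lemma \ref{lem:blup}, points of higher type are neither changed nor created.

Apply Lemma \ref{lem:twist} to each component of $E|_S$ that has no clean
point. Afterwards, every $E_l$ that meets $S$ belongs to $P$, and the generic
stabilizers of the components of $E|_S$ are clean. At each $q\in S$, the clean
elements thus form a subgroup containing the group $R_q$ of
\S\ref{subsec:age}.

Suppose that $S$ still has unclean points. Let $\mu$ be the greatest
multiplicity $|G_q/R_q|$ of such a point, and let $\Sigma$ be the closed set of
unclean points of multiplicity $\mu$. Let $q$ be a general point of an
irreducible component $\Sigma_0$ of $\Sigma$. Some nontrivial coset of $R_q$
consists of unclean elements. Choose $g$ in this coset as in Lemma
\ref{lem:age}. Its sector $C$ in $S$ contains $\Sigma_0$ and consists of
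unclean points. In particular, $C$ is closed in $\cX$.

The ages of $g$, multiplied by $M:=\ord g$, define a weighted centre on $S$
with weights $<M$. Lift it to $\cX$ by giving weight $M$ to the ideal of $S$
(\S\ref{subsec:wt}), and then raising to $2M$ the weights of the ideals $(x_a)$
of the branches $a\in I$. This is intrinsic, and \eqref{eq:homog} holds. Blow
up, add $F$ to $\Delta$, and apply Lemma \ref{lem:twist} to the new component
of $E|_S$ if it has no clean point.

By Lemma \ref{lem:age}, all points of $S$ over $C$ now have multiplicity
$<\mu$. So $\Sigma$ has been replaced by $\Sigma\setminus C$, which has fewer
irreducible components. By induction on $\mu$ and on the number of components,
$S$ becomes clean.

Finally, suppose that all singular points of $\cX$ are clean. The sector of an
unclean element is then disjoint from $\Sing\cX$. We repeat the last argument
on the smooth locus of $\cX$, where $R_q=1$ because there are no reflections.
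Here we choose $c_1$ and, at points of $P$, $z$ to be eigenfunctions, and we
use the ages as weights for all coordinates. The exceptional divisors are added
neither to $P$ nor to $\Delta$. On the smooth locus, the trace is the ideal of
the divisor $(z=0)$ of $P$, and we replace the latter by its strict transform.
The strict transforms of $c_1$ and $z$ are again units or coordinates, so we
keep a marking and a trace. The same induction terminates, by Lemma
\ref{lem:age}.
\end{proof}

\section{Singularities of index two}\label{sec:slc}

\begin{lemma}\label{lem:slc}
Every quotient $W/G$ as in Definition \ref{def:list} is Cohen--Macaulay and
slc, of index at most two. It is Gorenstein if $\theta/v$ is invariant.
\end{lemma}

\begin{proof}
The function $h$ vanishes on no component of $(v=0)\subset V$. So $W$ is the
blowing-up of the ideal $(v,h)$, and is a reduced local complete intersection.
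By adjunction, $\omega_W$ is generated by $\theta/v$ where $s\neq\infty$, and
by $\theta/h=s^{-1}\theta/v$ where $s\neq0$.

On each branch of $V$, the form $\theta/v$ has logarithmic poles along a normal
crossings divisor. It therefore has at most a simple pole along every prime
divisor over that branch. The same is true of $\theta/h$ over $(s\neq0)$. Thus
the normalization of $W$, with its conductor, is log canonical. In particular,
the conductor is reduced. A singular one-dimensional Gorenstein local ring with
reduced conductor is a node, since the colength of the conductor in the
normalization is twice its colength in the ring. So $W$ is slc.

Suppose that $g\neq1$ fixes a prime divisor of $W$ pointwise. By Definition
\ref{def:list}(1), this divisor is a component of $(v=h=0)\times\IP^1$. At its
general point, $\theta/h$ is a $g$-invariant generator of $\omega_W$. This
excludes a reflection at a smooth point. It also excludes an interchange of the
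two branches of a node, which would reverse the sign of the residue. So the
point is a node whose branches are preserved by its stabilizer. The quotient is
again a node, and a generator of its dualizing sheaf pulls back to a generator.

Consequently, $W/G$ has only nodes in codimension one, and $\omega_{W/G}$ pulls
back to $\omega_W$ in codimension one. As a finite quotient in characteristic
zero, $W/G$ is Cohen--Macaulay. The squares of the generators above are
invariant, so they descend to generators of $\cO(2K_{W/G})$. (If $r=0$, only
$\theta/v$ is needed.) If $\theta/v$ is invariant, then the generators
themselves descend. Log canonicity passes to the quotient by
\cite[Prop.\,5.20]{KM}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:gor}(1)]
Take the model given by Lemma \ref{lem:clean}. Blow up the closed substack
$H\cap\Delta$, and let $X'$ be the coarse space of the result. Then $X'\to X$
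is projective and birational, and is an isomorphism over $U$.

Let $q\in\cX$, and choose coordinates as in Lemma \ref{lem:coords}(1). Let $v$
be the product of the equations of the components of $\Delta$ at $q$, and count
the other $v_l$ among the $y_j$. The centre is given by $(v,h)$. If
$q\in\Delta$, we have to show that $h$ can be put equivariantly in the form
\eqref{eq:pzh}. If $k=1$, we simply take $z$ to be $1$ or a semi-invariant
coordinate.

Suppose that $k\geq2$. Replace $z$ by the average of the functions
$\tau(g)^{-1}gz$, $g\in G_q$. This average has the same poles as $z$, so it
still generates $\Lambda$ modulo $v_P\oO$. Now $z-z_0\in\oO$ is
semi-invariant. Lift its restrictions to the branches to functions
$\rho_a\in\cO$ such that $g\rho_a=\tau(g)\rho_{g(a)}$, and set
$$
\varphi_b:=\frac1{k-1}\sum_a\rho_a-\rho_b,\qquad\text{so that}\quad
\sum_{b\neq a}\varphi_b=\rho_a .
$$
Replace $c_b$ by $c_b+x_b\varphi_b$ if $b\in I$, and replace $x_b$ by
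$x_b/(1+x_b\varphi_b)$ if $b\notin I$. This change is equivariant, multiplies
$p$ by a unit, and replaces $t_b$ by $t_b+\varphi_b$. In the new coordinates,
$z=z_0$, as required.

Since $q$ is clean and there are no reflections, $G_q$ satisfies Definition
\ref{def:list}, and $(\theta/v)^{\otimes m}$ is invariant. So the germs of $X'$
over $q$ belong to $\cS_d$. Both theorems follow from Lemma \ref{lem:slc}.
\end{proof}

\section{Odd monodromy}\label{sec:mon}

\begin{lemma}\label{lem:obstr}
Let $X'$ be slc, with $K_{X'}$ Cartier. Let $S$ be a component of the locus of
points with $k\geq2$ branches in an open normal crossings subset of $X'$. Let
$Q$ be a prime divisor of the normalized closure of $S$. Then the monodromy
$\pi$ of the branches around $Q$ is even or of order two.
\end{lemma}

\begin{proof}
We use adjunction in the following form \cite[\S4.1]{K2}. Suppose that $(Y,D)$
is log canonical, with $D\geq0$, and that $Y'$ is the normalization of a
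component of $D$ of coefficient one. Then the Poincar\'e residue identifies
$(K_Y+D)|_{Y'}$ with $K_{Y'}+D'$, where $D'\geq0$ and $(Y',D')$ is log
canonical.

Order the branches at a point of $S$. Let $(Y_1,D_1)$ be the component of the
normalization of $X'$ that contains the first branch, with its conductor. Apply
adjunction along the intersection with the second branch, then with the third,
and so on. The divisors involved have coefficient one, because $X'$ is normal
crossings along $S$. We arrive at a log canonical pair $(Y_k,D_k)$, with
$D_k\geq0$ and $Y_k$ finite over $X'$. Over $S$, $Y_k$ is a component of the
covering given by the orderings of the branches. So it is Galois over the
normalized closure of $S$.

Let $\widetilde Q\subset Y_k$ be a prime divisor over $Q$. Take a generator of
$\omega_{X'}$ at the image of the generic point of $Q$, and let $\vartheta$ be
its iterated residue. The order $j$ of $\vartheta$ along $\widetilde Q$ is an
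integer, and $-j$ is the coefficient of $\widetilde Q$ in $D_k$. Hence
$j\in\{0,-1\}$.

The inertia group of $\widetilde Q$ is generated by $\pi$. It acts trivially on
$\widetilde Q$, and multiplies a suitable uniformizer by a root of unity
$\zeta$ of order $\ord\pi$. So it multiplies the leading term of $\vartheta$ by
$\zeta^{j+1}$. On the other hand, the iterated residue is alternating in the
ordering of the branches. Therefore,
$$
\zeta^{j+1}=\sgn\pi .
$$
If $j=-1$, then $\pi$ is even. If $j=0$, then $\pi^2=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gor}(2) and (3)]
The normalized closure of $U_k$ in $X'$ is proper and birational over that in
$X$. So the given divisor has a strict transform, with the same monodromy, and
(2) follows from Lemma \ref{lem:obstr}.

For (3), consider an arc with generic point in a component $S$ of $U_k$, whose
monodromy $\pi$ is odd and of order $>2$. Lift the arc to a resolution of the
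closure of $S$ in which the complement of $S$ is a simple normal crossings
divisor. Then $\pi=\prod\pi_l^{a_l}$, where the $a_l$ are the orders of contact
of the arc with the components of this divisor, and the $\pi_l$ are the
commuting local monodromies. The monomial valuation with weights $a_l/\gcd(a)$
is divisorial, and $\pi$ is a power of its monodromy $\pi_0$. So $\pi_0$ is
also odd and of order $>2$.

The centre of this valuation lies outside $X^{\nc}$, because the covering by
branches extends to an \'etale covering of the normalized closure of $S$ in
$X^{\nc}$. After blowing up its successive centres finitely many times, the
valuation is given by a divisor on the normalized strict transform of the
closure of $S$ \cite[Lemma 2.45]{KM}. The argument for (2) now applies.
\end{proof}

\section{Appendix. Orbifolds and weighted blowings-up}\label{sec:app}

\subsection{Normal crossings pairs}\label{subsec:orb}
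An \emph{orbifold} is a reduced separated Deligne--Mumford stack of finite type
over $\Bbbk$ which is generically a scheme. At a closed point $q$, it has an
affine \'etale \emph{chart} $V$ with an action of the stabilizer $G_q$, and its
coarse space is \'etale-locally $V/G_q$. We shrink charts freely in the \'etale
topology.

A \emph{normal crossings pair} $(\cX,E)$ consists of an orbifold and a sum
$E=\sum E_l$ of connected Cartier divisors, satisfying two conditions. First,
$\cX\setminus E$ is a scheme. Secondly, every point has a chart with \'etale
coordinates $(x,v,y)$ in which $\cX=(x_1\cdots x_k=0)$ and the divisors $E_l$
through the point are the $(v_l=0)$. If $k=1$, then $x_1$ is a dummy variable,
fixed by $G_q$.

The group $G_q$ acts faithfully on the sum of the fibres of the $\cO(E_l)$, so
it is abelian. Indeed, if $g$ acts trivially on these fibres, then its fixed
locus in $(x=0)$ is not contained in $E$, and hence $g=1$.

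An element $g\neq1$ is therefore determined by its eigenvalues on the
$\cO(E_l)$. The points whose stabilizers contain an element with these
eigenvalues form a closed subset, given locally by the fixed locus of $g$. Its
connected component through $q$ is the \emph{sector} of $g$. There are finitely
many sectors, and the eigenvalue of $g$ on any line bundle is constant along
its sector.

\subsection{Weighted blowings-up}\label{subsec:wt}
A \emph{weighted centre} is a filtration of $\cO_{\cX}$ by ideals, given
locally by assigning integer weights $\operatorname{wt}u\geq0$ to coordinates
$u$ as above. Its $n$th ideal is generated by the monomials of weight $\geq n$.
The \emph{weighted blowing-up} is the stack-theoretic Proj of the associated
Rees algebra \cite{ATW,W}. It induces a projective morphism of coarse spaces.

Locally, we introduce a variable $f$, substitute $u=f^{\operatorname{wt}u}u'$,
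remove the locus where all $u'$ of positive weight vanish, and divide the
hypersurface $(x_1'\cdots x_k'=0)$ by $\IG_m$. Charts are obtained by setting
one $u'$ of positive weight equal to $1$. Homogeneous functions that vanish at
a point and have independent differentials remain independent on such a chart.

If the centre lies in $E$, we get a normal crossings pair again. Its boundary
consists of $F=(f=0)$ and the strict transforms of the $E_l$, split into
connected components.

Let $S\subset\cX$ be a stratum, locally a coordinate subspace of $(x=0)$
transverse to $E$. A weighted centre on $S$ whose support is closed in $\cX$
can be lifted as follows. Choose $M$ at least as large as all its weights, and
take the filtration generated by the inverse images in $\cO_{\cX}$ of its
ideals of degree $\leq M$. Locally, this gives weight $M$ to the equations of
$S$ and keeps the other weights. The strict transform of $S$ is the given
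blowing-up of $S$.

\begin{theorem}[{W{\l}odarczyk \cite[\S2]{W}, embedded nc-preserving
resolution}]\label{thm:W}
Let $Z$ be a smooth Deligne--Mumford stack in characteristic zero, $E$ a simple
normal crossings divisor on $Z$, and $Y\subset Z$ a reduced closed substack
with no component in $E$. Then there is a finite sequence of weighted
blowings-up, with centres adapted to the successive boundaries (the transforms
of $E$ together with the exceptional divisors), after which the strict
transform of $Y$ has normal crossings transverse to the boundary. The centres
lie over the set of points of $Y$ where $Y$ does not already have normal
crossings transverse to $E$.
\end{theorem}

\subsection{Ages and multiplicities}\label{subsec:age}
Let $(S,E)$ be a normal crossings pair with $S$ smooth. Choose coordinates
$(v,y)$ at $q$ in which $G_q$ is diagonal. Fix an identification of the roots
of unity with $\IQ/\IZ$. The \emph{age} of $g$ on an eigenfunction is the
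representative in $[0,1)$ of its eigenvalue.

Let $e_l$ be the order of the generic stabilizer of $(v_l=0)$, and let
$R_q\subset G_q$ be the product of these generic stabilizers. It is the
subgroup generated by all reflections of the chart of $S$.

The coarse space is locally the toric variety of the positive orthant, for the
lattice generated by $\IZ^{\dim S}$ and the age vectors of the elements of
$G_q$. The primitive vectors of the orthant are the unit vectors, divided by
$e_l$ in the case of $v_l$. They generate a sublattice of index
$$
\mu(q):=|G_q/R_q|,
$$
which we call the \emph{multiplicity} of $q$. The multiplicity is upper
semicontinuous. It depends only on the coarse space, being the order of the
local fundamental group of its smooth locus.

\begin{lemma}\label{lem:age}
Every nontrivial coset of $R_q$ contains an element $g$ whose age on each $v_l$
is $<1/e_l$. The ages of such an element, multiplied by $\ord g$, define a
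weighted centre supported on its sector $C$. Every point of the blowing-up over
a point $q'\in C$ has multiplicity $<\mu(q')$.
\end{lemma}

\begin{proof}
The first assertion is clear. Use the ages as weights. Every monomial in the
expansion of an eigenfunction of age $a$ has weight $\equiv a$ modulo $\IZ$,
hence weight $\geq a$. So the filtration is generated by all eigenfunctions of
$g$, each in the degree given by its age. It is therefore independent of the
coordinates.

The nonzero ages, and the orders $e_l$ for the divisors containing $C$, are
constant along $C$. At any $q'\in C$, the age vector is thus a nonzero lattice
point $\sum b_ju_j$, where the $u_j$ are the primitive vectors and
$0\leq b_j<1$. On the coarse space, the blowing-up is the star subdivision
along this vector. Its maximal cones have multiplicities at most
$b_j\,\mu(q')<\mu(q')$.
\end{proof}

\end{document}
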